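\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\sind}{\operatorname{s\text{-}ind}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}

\title[SL cones of bounded index]{Special Lagrangian cones of bounded stability index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The obstructions to deforming a special Lagrangian (SL) conifold are counted by the stability indices of its singularities. We prove that, in every dimension $m\geq3$, this index controls neither the density nor the topology of a SL cone in $\C^m$ with immersed link.

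More precisely, for $m\geq 4$ every connected SL link is a connected summand of the links of infinitely many rigid SL cones of index exactly $m(m+1)$. For $m=3$ the same holds with index at most $32$ and no claim of rigidity. The new links equidistribute in the sphere, and we compute the limit of their spectra. We also obtain Hamiltonian stable minimal Lagrangian immersions into $\C P^n$, $n\geq3$, of arbitrarily large volume and first Betti number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

A submanifold of a Calabi-Yau manifold is \textit{special Lagrangian} (SL) if it is calibrated by the real part of the holomorphic volume form \cite{harveylawson}. Smooth compact SLs move in smooth moduli spaces \cite{mclean}. To compactify these spaces one has to understand singular SLs, and the simplest singularities are those modelled on SL cones in $\C^m$.

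The corresponding deformation theory is due to Joyce \cite{joyce:II} for compact SLs and to Pacini \cite{pacini:I} for conifolds in $\C^m$. In both cases the moduli space is locally the zero set of a map with values in a finite-dimensional obstruction space. If there are no large ends, or if they decay, each singularity contributes to the dimension of this space an integer which depends only on its cone $\cone$: the \textit{stability index} $\sind(\cone)$. Cones of index zero are called \textit{stable}, and stability is the hypothesis of the smoothness and gluing theorems for singular conifolds in \cite{pacini:I}, \cite{pacini:II}. In general, one expects a cone of larger index to need more parameters in order to appear in a generic family. This suggests approaching the compactification problem by listing cones in order of increasing index \cite{joyce:V}, \cite{haskins}. The basic question is then whether the list is finite at each step: \textit{does a bound on the stability index bound the complexity of a SL cone?}

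The evidence has pointed towards a positive answer. Haskins \cite{haskins} proved that the Harvey-Lawson cone is the only stable $T^2$-cone in $\C^3$, and bounded the index of any $T^2$-cone from below in terms of its spectral genus. Korevaar's eigenvalue estimate \cite{korevaar} shows that, in $\C^3$ and for links of fixed genus, the index bounds the density. The higher genus links of Haskins and Kapouleas \cite{haskinskapouleas} consist of many spheres joined by a few thin necks each, so they have many small eigenvalues and large index. Further higher genus examples were recently found by Heller, Pedit and Ouyang \cite{hpo}. In higher dimensions the index has been computed for a number of homogeneous cones \cite{joyce:II}, \cite{ohnita}; see \cite{dimlergaia} for a recent account of the role of stability in gluing problems.

The goal of this paper is to show that, for cones with immersed link, the answer is negative in every dimension. Our main result, Theorem \ref{thm:main}, starts from \textit{any} SL cone with connected link $\Sigma$. It produces a sequence of SL cones whose links are connected sums of more and more almost isometric copies of $\Sigma$ and of copies of $\Sph^1\times\Sph^{m-2}$. Their densities and first Betti numbers tend to infinity, but
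\begin{equation*}
\sind=m(m+1)\ \ \text{if } m\geq4,\qquad\qquad 12\leq\sind\leq32\ \ \text{if } m=3.
\end{equation*}
Thus the cones of one fixed index already contain approximate copies of all SL cones. For $m\geq4$ the new cones are also rigid. To our knowledge, no infinite family of rigid SL cones was known in any fixed dimension. Their projections to $\C P^{m-1}$ are Hamiltonian stable minimal Lagrangians without continuous symmetries, whereas the published examples known to us are homogeneous \cite{oh}, \cite{amarzayaohnita}, \cite{bedulligori}.

The idea is to join many rotated copies of $\Sigma$ by small Lawlor necks. In the usual gluing constructions each piece keeps its own low eigenfunctions. We instead put so many necks on each copy that their total capacity tends to infinity. A function of bounded energy must then take almost the same value on all sheets through a given point, so it is close to a function on the ambient sphere. The spectrum of the link therefore converges to that of a multiple of the sub-Laplacian of $\Sph^{2m-1}$. This one fact solves the linearized gluing problem, however degenerate $\Sigma$ may be, and computes the index.

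Several ingredients come from earlier work. Lawlor necks \cite{lawlor} are standard in SL gluing \cite{joyce:V}, \cite{pacini:II}, and gluing constructions for SL cones were introduced in \cite{haskinskapouleas}. We prepare the sheets using a singular solution of the linearized equation, as in Kapouleas' doubling constructions \cite{kapouleas}. The effect of many small holes of large total capacity is familiar from Rauch and Taylor \cite{rauchtaylor}. The idea of closing up equidistributed pieces by a matching argument is due to Bowen \cite{bowen} and to Kahn and Markovic \cite{kahnmarkovic}. Our use of many random generators follows the principle of Alon and Roichman \cite{alonroichman}.

The paper is organized as follows. Section \ref{s:cones} reviews the index and introduces the limit spectrum. Section \ref{s:defs} describes Legendrian deformations and the necks. Section \ref{s:setup} constructs the approximate solutions. Section \ref{s:laplace}, the core of the paper, studies their Laplace operator. The main results are stated and proved in Section \ref{s:main}.

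\

\textbf{Important remark:} Throughout, $m\geq3$ and $n:=m-1$. Links are immersed submanifolds. We do not prove that the links we construct are embedded, cf. Remark \ref{rem:immersed}.

\section{Special Lagrangian cones}\label{s:cones}

\subsection{The stability index}\label{ss:index}

Let $\Sph$ be the unit sphere of $\C^m$, $\langle\cdot,\cdot\rangle$ the real inner product and $(\cdot|\cdot)$ the Hermitian one. The contact form on $\Sph$ is $\eta:=\langle iz,dz\rangle$. We use the convention $\Delta=d^*d$.

\begin{definition}
Let $\Sigma^n$ be a closed manifold. An immersion $\iota:\Sigma\rightarrow\Sph$ is \textit{Legendrian} if $\iota^*\eta=0$. Any orthonormal tangent frame $e_1,\dots,e_n$ then gives a unitary basis $\iota,e_1,\dots,e_n$ of $\C^m$. The \textit{phase} $\theta:\Sigma\rightarrow\R/\pi\mathbb{Z}$ is defined by $\det(\iota,e_1,\dots,e_n)=\pm e^{i\theta}$. Whenever $|\theta|<\pi/2$ we orient $\Sigma$ so that the sign is positive.

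We call $\iota$ a \textit{SL link} if $\theta\equiv0$. The cone $\cone$ over it is then a \textit{SL cone}, with \textit{density} $\vol(\Sigma)/\vol(\Sph^n)$.
\end{definition}

The mean curvature vector of a Legendrian in $\Sph$ is $i\nabla\theta$. For a traceless Hermitian matrix $A$ set $\mu_A(z):=\langle Az,z\rangle$. On any SL link the constants, the real linear functions and the moment maps $\mu_A$ restrict to eigenfunctions of $\Delta$ with eigenvalues $0$, $m-1$ and $2m$ respectively, cf. \cite{joyce:II} Section 3.

\begin{definition}\label{def:index}
Let $\cone$ be a SL cone with connected link. Its \textit{stability index} $\sind(\cone)$ is the number of eigenvalues of the link in $[0,2m]$, counted with multiplicity, minus the dimension of the space spanned by the above restrictions. The cone is \textit{rigid} if every eigenfunction with eigenvalue $2m$ is the restriction of some $\mu_A$.
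\end{definition}

We will need the following conservation law.

\begin{lemma}\label{l:conservation}
If $\iota$ is Legendrian and $|\theta|<\pi/2$, then $\int_\Sigma(\mu_A\circ\iota)\sin\theta=0$ for all $A$.
\end{lemma}
\begin{proof}
The contraction of $dz_1\wedge\dots\wedge dz_m$ with the vector field $Az$ is closed because $A$ is traceless, so it is exact. Its value on $e_1,\dots,e_n$ is $\det(A\iota,e_1,\dots,e_n)=(\mu_A\circ\iota)e^{i\theta}$. Now apply Stokes' theorem.
\end{proof}

\subsection{The limit spectrum}\label{ss:limit}

Write $\C^m=\C e_0\oplus\C^n$ and set
\begin{equation*}
G:=\{g\in\mathrm{U}(m):\det g=\pm1\}.
\end{equation*}
The center $Z$ of $G$ is generated by $e^{i\pi/m}$, and $G/Z$ is connected. Let $G_0$ be the stabilizer of $e_0$ and let $K:=\mathrm{O}(n)\subset G_0$. Given a SL link $\iota$ and $p\in\Sigma$, an \textit{adapted frame} at $p$ is an element $\gamma\in G$ such that $\gamma e_0=\iota(p)$ and $\gamma\R^n=\iota_*T_p\Sigma$. The adapted frames at $p$ form a coset $\gamma K$.

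All $L^p$ norms will be taken with respect to normalized (probability) measures, and $\|\cdot\|$ denotes the $L^2$ norm. Recall that $L^2(\Sph;\C)=\bigoplus\mathcal{H}^{k,l}$, where $\mathcal{H}^{k,l}$ consists of the harmonic polynomials of bidegree $(k,l)$. These are pairwise inequivalent irreducible representations of $G$. Set
\begin{equation}\label{eq:limitspectrum}
\lambda_{k,l}:=2kl+(m-1)(k+l),\qquad \E(F):=\sum\lambda_{k,l}\|F_{k,l}\|^2.
\end{equation}
We call the numbers $\lambda_{k,l}$, with multiplicities $\dim\mathcal{H}^{k,l}$, the \textit{limit spectrum}. It is discrete. For $m\geq4$ its part in $[0,2m]$ is
\begin{equation}\label{eq:table}
\begin{array}{l|cccc}
\text{bidegree}&(0,0)&(1,0),(0,1)&(2,0),(0,2)&(1,1)\\ \hline
\text{eigenvalue}&0&m-1&2m-2&2m\\
\text{multiplicity}&1&2m&m(m+1)&m^2-1.
\end{array}
\end{equation}
For $m=3$ one must add the bidegrees $(3,0),(0,3)$, with eigenvalue $6$ and multiplicity $20$.

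\begin{lemma}\label{l:average}
Let $\iota$ be any SL link and $F\in L^2(\Sph)$. Then the function $\Phi(g,x):=F(g\iota(x))$ on $G\times\Sigma$ satisfies $\|\Phi\|=\|F\|$ and $\|\nabla_x\Phi\|^2=\E(F)$.
\end{lemma}
\begin{proof}
The first claim holds because $G$ is transitive on $\Sph$. By Schur orthogonality in the variable $g$, it suffices to prove the second for $F\in\mathcal{H}^{k,l}$. The group $G_0$ acts irreducibly on the real vector space $\C^n$, so the average over $G_0$ of the projection onto $\R^n$ is half the identity. Thus $\|\nabla_x\Phi\|^2$ is half the squared norm of the component of $\nabla F$ in $\ker\eta$. This equals $\frac12[(k+l)(k+l+2m-2)-(k-l)^2]\|F\|^2=\lambda_{k,l}\|F\|^2$.
\end{proof}

\section{Deformations of Legendrian submanifolds}\label{s:defs}

We will always work on regions with a natural length scale $\rho$. The notation $u=O(M)$ includes derivatives: it means $\rho^k|\nabla^ku|\leq C_kM$ for all $k\geq0$.

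\subsection{First case: graphs over a Legendrian}\label{ss:graphs}

Let $\iota$ be Legendrian. Its second fundamental form is encoded by the symmetric tensor $h(X,Y,W):=\langle\partial_XY,iW\rangle$. Given a function $f$ with $|h||\nabla f|$ small, let $w$ be the small tangent vector solving $w-\frac12h(w,w,\cdot)=\nabla f$ and set
\begin{equation*}
z_f:=(1+2if)\iota+iw,\qquad \iota_f:=z_f/|z_f|.
\end{equation*}
Differentiation gives
\begin{equation}\label{eq:dz}
\partial_Xz_f=i\big(2df(X)-\langle w,X\rangle\big)\iota+(1+2if)X+i\nabla_Xw-h(X,w,\cdot).
\end{equation}
It follows that $\langle iz_f,\partial_Xz_f\rangle=2df(X)-2\langle w,X\rangle+h(X,w,w)=0$, so $\iota_f$ is Legendrian. The point $\iota_f(x)$ depends only on the 1-jet of $f$ at $x$. We have thus defined a local contactomorphism from a neighbourhood of the zero section of $J^1\Sigma$ to $\Sph$.

A \textit{scale function} is a Lipschitz function $\rho:\Sigma\rightarrow(0,1]$ such that $h=O(\rho^{-1})$. For a small constant $c$, the intrinsic ball $B_x$ of radius $c\rho(x)$ is then a graph with controlled geometry, and the usual elliptic estimates hold on it after rescaling. For a tensor $T$, let $[T]_x$ be the sum of $\sup_{B_x}|T|$ and of $\rho(x)^{1/2}$ times its $C^{1/2}$ seminorm on $B_x$. Set
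\begin{equation*}
|f|_x:=[f]_x+\rho(x)^{-1}[\nabla f]_x+[\nabla^2f]_x.
\end{equation*}

\begin{lemma}\label{l:phase}
If $|f|_x$ is small for all $x$, then $\iota_f$ is an immersion with $|\iota_f-\iota|+|d\iota_f-d\iota|\leq C|f|_x$. Its phase is
\begin{equation}\label{eq:phase}
\theta_f=\theta-(\Delta-2m)f+Q(f),
\end{equation}
where $Q$ is a smooth function of the 2-jet of $f$, vanishing to second order at zero. For any two such functions,
\begin{equation*}
[Q(f)-Q(f')]_x\leq C(|f|_x+|f'|_x)|f-f'|_x.
\end{equation*}
The constants depend only on those in the definition of the scale function.
\end{lemma}
\begin{proof}
Let $\mathrm{Id}+B$ be the matrix of the vectors $z_f,\partial_{e_1}z_f,\dots,\partial_{e_n}z_f$ in the basis $\iota,e_1,\dots,e_n$. Then $\theta_f-\theta=\arg\det(\mathrm{Id}+B)$. Differentiating the equation for $w$ gives
\begin{equation*}
(\mathrm{Id}-h(w,\cdot,\cdot))\nabla w=\nabla^2f+\tfrac12(\nabla h)(w,w,\cdot).
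\end{equation*}
Hence $B$ is a smooth function of $(f,\rho^{-1}\nabla f,\nabla^2f)$ which vanishes at the origin and depends smoothly on the bounded parameters $\rho$, $\rho h$, $\rho^2\nabla h$. By Equation \ref{eq:dz}, the linear part of $\operatorname{Im}\operatorname{tr}B$ is $2mf-\Delta f$. The claims follow from Taylor's theorem.
\end{proof}

\subsection{Second case: graphs in a standard chart}\label{ss:chart}

Identify $(\tau,\zeta)\in\R\times\C^n$ with the point of $\Sph$ on the ray through $(1+i\tau,\zeta)$. Write $\zeta=x+i\xi$ and $\tau=2u-x\cdot\xi$. On the hyperplane $\{(1+i\tau,\zeta)\}$ we have
\begin{equation}\label{eq:chart}
\langle iz,dz\rangle=d\tau+\langle i\zeta,d\zeta\rangle=2(du-\xi\cdot dx).
\end{equation}
Any function $u(x)$ therefore defines a Legendrian, by $\xi=\nabla u$. We call it the \textit{graph} of $u$. Set $d_\nu:=\diag(e^{i\nu},e^{-i\nu/n},\dots,e^{-i\nu/n})\in G$; these matrices commute with $G_0$.

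\begin{lemma}\label{l:charts}
Let $r$ be small and let $u$ be defined on an annulus $|x|\asymp r$. Assume that, at scale $r$, $\nabla u=O(r)$ and $u=O(M)$ for some $M\leq r$. On a slightly smaller annulus the following hold.
\begin{enumerate}
\item Let $|\nu|\leq r^{3/2}$. Then $d_\nu$ maps the graph of $u$ to the graph of $u+\nu/2+O(|\nu|r^2)$. Any $g\in G$ with $|g-\mathrm{Id}|\leq|\nu|$ maps it to the graph of $u+O(|\nu|)$.
\item Fix a SL link $\iota$ and let $\gamma$ be an adapted frame at $p$. Then $\gamma$ maps the graph of $u$ to $\iota_f$, where $f=u+O(r^3+Mr)$ in the normal coordinates at $p$ determined by $\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The displacement is $o(r)$ together with its scaled derivatives, so the image is a graph. By Equation \ref{eq:chart}, along a flow $e^{i\nu A}$ the function $u$ evolves by $\partial_\nu u=\frac12\langle Az,z\rangle$, evaluated at the point $z=(1+i\tau,\zeta)$ of the graph. This is $O(|A|)$, and for the flow $d_\nu$ it is $\frac12(1+\tau^2-|\zeta|^2/n)=\frac12+O(r^2)$.

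(2) Let $(y,\xi',f)$ be the coordinates on $J^1\Sigma$ induced by the normal coordinates. The transition $(x,\xi,u)\mapsto(y,\xi',f)$ is a contactomorphism which fixes the origin and has differential $\mathrm{Id}$ there. So $df-\xi'\cdot dy=c\,(du-\xi\cdot dx)$ for a function $c$ with $c(0)=1$. Restricting to $\{u=0\}$, we see that on this hyperplane $f$ vanishes to third order at the origin. Thus $f-u$ is the sum of a function vanishing to third order and of $u$ times a function vanishing at the origin. Along the graph this gives $y=x+O(r^2)$ and $f(y)=u(x)+O(r^3+Mr)$. Finally, $u(x)-u(y)=O(Mr)$.
\end{proof}

\subsection{Lawlor necks}\label{ss:lawlor}

Fix $c_1,\dots,c_n>0$ with $c_1\neq c_2$ and $\prod c_k=n^{-2}$. For $s\in\R$ set
\begin{equation*}
P(s):=\frac{\prod_k(1+c_ks^2)-1}{s^2},\qquad \psi_k(s):=\int_{-\infty}^s\frac{c_k\,ds}{(1+c_ks^2)\sqrt{P(s)}}.
\end{equation*}
Lawlor \cite{lawlor} proved that $\sum\psi_k(\infty)=\pi$ and that
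\begin{equation*}
\zeta_k=e^{i\psi_k(s)}(c_k^{-1}+s^2)^{1/2}\,y_k,\qquad (s,y)\in\R\times\Sph^{n-1},
\end{equation*}
defines a SL submanifold of $\C^n$. On it $\langle i\zeta,d\zeta\rangle=ds/\sqrt P$ is exact, so it lifts to a Legendrian in the standard chart. Let $\Lambda_t\subset\Sph$ be the image of this lift under $(\tau,\zeta)\mapsto(t^2\tau,t\zeta)$. Set
\begin{equation*}
a:=\diag(1,e^{i\psi_1(\infty)},\dots,e^{i\psi_n(\infty)})\in G_0.
\end{equation*}

Let $\Gamma(x):=\log|x|$ if $n=2$ and $\Gamma(x):=|x|^{2-n}/(2-n)$ if $n\geq3$. As $s\rightarrow-\infty$ we have $\psi_k=|s|^{-n}+O(|s|^{-n-2})$, and $\psi_k(\infty)-\psi_k$ has the same expansion as $s\rightarrow\infty$. It follows that, for a fixed large $R$ and $|x|\geq Rt/10$, one end of $\Lambda_t$ is the graph of a function $u^+$ and the other is the image under $a$ of the graph of a function $u^-$, where
\begin{equation}\label{eq:neckends}
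u^\pm=\pm t^n\Gamma+c^\pm(t)+O(t^{n+2}|x|^{-n}),\qquad |c^\pm(t)|\leq Ct^2|\log t|.
\end{equation}
The tangent spaces of the cone over $\Lambda_t$ are spanned by $(1+i\tau,\zeta)$ and its derivatives, and $|d\tau|\leq|\zeta|$. So the phase of $\Lambda_t$ is $O(|\zeta|)$ where $|\zeta|$ is small.

The assumption $c_1\neq c_2$ is needed for the next lemma.

\begin{lemma}\label{l:generation}
Every element of $G_0$ is a product of a bounded number of elements of $K\cup aKa^{-1}$.
\end{lemma}
\begin{proof}
Since $0<|\psi_1(\infty)-\psi_2(\infty)|<\pi$, the matrix $a$ does not normalize $\mathfrak{so}(n)$. The real $\mathfrak{so}(n)$-module $\mathfrak{su}(n)/\mathfrak{so}(n)$ is irreducible, so the two Lie algebras generate $\mathfrak{su}(n)$. As $K$ meets both components of $G_0$, the two groups generate $G_0$. By Baire's theorem the products of some fixed length contain an open set. Finitely many translates of this set cover $G_0$.
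\end{proof}

\section{Setting up the gluing problem}\label{s:setup}

From now on we fix a connected SL link $\iota:\Sigma\rightarrow\Sph$. Constants may depend on it, but not on the small parameter $t$. Set
\begin{equation*}
\alpha:=\frac1{50n},\quad \beta:=\frac1{4n},\quad\kappa:=n-\alpha,\quad r_1:=t^{1-\beta},\quad \ell:=t^{(n-2+\alpha)/n}.
\end{equation*}
Then $t\ll r_1\ll\ell\ll1$. The necks will have size $t$, will be attached at radius $r_1$ and will be spaced at distance $\ell$. Given a scale $\rho\in[t,\ell]$ we define the weight
\begin{equation*}
\sigma:=t^{-2}(t/\rho)^\kappa.
\end{equation*}
Its smallest value is $\sigma(\ell)=t^{-2\alpha}\ell^\alpha$, so
\begin{equation}\label{eq:sigma}
t^{-\alpha}|\log t|\leq\sigma\leq t^{-2},\qquad \sigma(\ell)\leq t^{-2\alpha},\qquad t^2\sigma\geq ct^{1/4}\ \text{ if }\rho\leq4r_1.
\end{equation}

\subsection{The model sheet}\label{ss:sheet}

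Choose $D\asymp\ell^{-n}$ pairs of \textit{marked points} $(p_j,q_j)$ in $\Sigma$. We require that the $2D$ points be at least $10\ell$ apart and that the pairs equidistribute in $\Sigma\times\Sigma$ as $t\rightarrow0$. For example, one can take cubical grids in volume-preserving charts and pair their points at random. On $\Sigma$, let $\rho$ be the minimum of $\ell$ and the distance to the marked points.

Let $\mathcal{K}:=\ker(\Delta-2m)$. We claim that there exist $t_j=(1+o(1))t$ such that
\begin{equation}\label{eq:balancing}
\sum_jt_j^n\big(Y(p_j)-Y(q_j)\big)=0\quad\text{for all }Y\in\mathcal{K}.
\end{equation}
Indeed, on $\mathcal{K}$ the linear form $D^{-1}\sum(Y(p_j)-Y(q_j))$ tends to zero, while the quadratic form $D^{-1}\sum(Y(p_j)-Y(q_j))^2$ tends to $2\|Y\|^2$. So we can take $t_j^n=t^n(1+Y_0(p_j)-Y_0(q_j))$ for a suitable small $Y_0\in\mathcal{K}$.

Let $\mathcal{G}_p$ be the Green's function of $\Delta-2m$ on $\mathcal{K}^\perp$, with pole at $p$. We normalize it so that $\mathcal{G}_p=\Gamma(y)+c(p)+O(|y|^{3-n})$ in normal coordinates. Set
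\begin{equation*}
\phi:=\sum_jt_j^n(\mathcal{G}_{p_j}-\mathcal{G}_{q_j}).
\end{equation*}
By Equation \ref{eq:balancing}, $(\Delta-2m)\phi=0$ away from the marked points.

To estimate $\phi$ at a given point, separate the term with the nearest pole and compare the rest of the sum with an integral. This bounds the rest and its gradient by $Ct^n\ell^{-n}=Ct^{2-\alpha}$, and its derivatives of order $k+2$ by $Ct^{2-\alpha}|\log t|\ell^{-k}$. Therefore
\begin{equation}\label{eq:phibound}
\phi,\ \nabla\phi,\ \nabla^2\phi=O(t^2\sigma)\quad\text{for }\rho\geq t.
\end{equation}
Moreover, there exist constants $c_j^\pm$ of size at most $Ct^{2-\alpha}$ such that
\begin{equation}\label{eq:phiexpansion}
\phi=\pm t_j^n\Gamma+c_j^\pm+O(\rho^3+t^{2-\alpha}\rho)\quad\text{for }t\leq\rho\leq4r_1,
\end{equation}
with the upper sign near $p_j$ and the lower sign near $q_j$. Set $\nu_j^\pm:=2(c_j^\pm-c^\pm(t_j))$.

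\subsection{Matching the sheets}\label{ss:matching}

Choose adapted frames $\gamma_j^+$ at $p_j$ and $\gamma_j^-$ at $q_j$, uniformly at random and independently. Set
\begin{equation}\label{eq:holonomy}
a_j:=d_{\nu_j^+-\nu_j^-}\,a,\qquad s_j:=\gamma_j^+a_j(\gamma_j^-)^{-1}.
\end{equation}
We will see that a neck fits between the point $p_j$ of the sheet $g\iota_\phi$ and the point $q_j$ of the sheet $gs_j\iota_\phi$. We therefore need a finite subset of $G$ which is almost invariant under all the $s_j$.

A compact connected Riemannian manifold of dimension $d$ can be partitioned, for all large $N$, into $N$ sets of equal volume and of diameter at most $CN^{-1/d}$ \cite{giganteleopardi}. Apply this to $G/Z$ with a bi-invariant metric, and lift to $G$. We obtain a partition $\{Q_v\}_{v\in V}$ of $G$ into cells of equal measure and diameter at most $t^4$, freely permuted by $Z$. Their number $N:=|V|$ is at most $t^{-C}$. Choose points $g_v\in Q_v$, $Z$-equivariantly.

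\begin{lemma}\label{l:matching}
For each $s\in G$ there exists a random permutation $\pi$ of $V$, commuting with $Z$, such that $\pi v=w$ with probability $N\vol(Q_vs\cap Q_w)$. In particular, $g_{\pi v}$ is within $2t^4$ of $g_vs$.
\end{lemma}
\begin{proof}
These numbers form a $Z$-invariant doubly stochastic matrix, which induces a doubly stochastic matrix on $V/Z$. By Birkhoff's theorem the latter is a convex combination of permutation matrices, which we may choose measurably in $s$. Since the cells are small, $Q_vs$ meets at most one cell in each $Z$-orbit. So each of these permutations has a natural equivariant lift to $V$.
\end{proof}

Let $\pi_j$ be the permutation obtained from $s_j$, independently for each $j$. Let $E_L$ be the span of the first $L$ eigenfunctions of $\Sigma$. We identify a family $(\Psi_v)_{v\in V}$ of functions on $\Sigma$ with the function $\Psi$ on $G\times\Sigma$ which equals $\Psi_v$ over $Q_v$.

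\begin{lemma}\label{l:concentration}
The frames and permutations can be chosen so that, for each fixed $L$ and uniformly over all families in $E_L$,
\begin{align*}
&\frac1{ND}\sum_{v,j}|\Psi_v(p_j)-\Psi_{\pi_jv}(q_j)|^2\\
&\qquad=\frac1D\sum_j\Ex\int_G|\Psi(g,p_j)-\Psi(gs_j,q_j)|^2dg+o(1)\|\Psi\|^2.
\end{align*}
On the right hand side, $\Ex$ denotes the average over all adapted frames in Equation \ref{eq:holonomy}.
\end{lemma}
\begin{proof}
The left hand side is the average of $D$ independent random quadratic forms, of norm at most $C_L$, on a space of dimension $LN$. By Lemma \ref{l:matching} its expectation is the sum on the right.

The matrix Hoeffding inequality (\cite{tropp} Theorem 1.3) states that the average of $D$ independent symmetric $d\times d$ matrices with mean zero and norm at most $M$ has norm greater than $\epsilon$ with probability at most $2d\exp(-D\epsilon^2/8M^2)$. In our case $\log N\leq C|\log t|$ and $D\geq ct^{-\alpha}$, so this probability tends to zero. To conclude, let $L\rightarrow\infty$ and $\epsilon\rightarrow0$ sufficiently slowly as $t\rightarrow0$.
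\end{proof}

We fix such a choice for each small $t$.

\subsection{The approximate solutions}\label{ss:approx}

For each pair $(v,j)$ consider the neck $g_v\gamma_j^+d_{\nu_j^+}\Lambda_{t_j}$. In the frame $g_v\gamma_j^+$ its first end is the image under $d_{\nu_j^+}$ of the graph of $u^+$. In the frame $g_vs_j\gamma_j^-$ its second end is the image under $d_{\nu_j^-}$ of the graph of $u^-$. The latter frame is within $2t^4$ of $g_{\pi_jv}\gamma_j^-$.

Now apply Equation \ref{eq:neckends} and Lemma \ref{l:charts}, with $M=t^{2-\alpha}$. For $Rt\leq\rho\leq4r_1$ the two ends take the form $g_v\iota_{\phi^+}$ near $p_j$ and $g_{\pi_jv}\iota_{\phi^-}$ near $q_j$, where
\begin{equation}\label{eq:neckexpansion}
\phi^\pm=\pm t_j^n\Gamma+c_j^\pm+O(t^{n+2}\rho^{-n}+\rho^3+t^{2-\alpha}\rho).
\end{equation}
Since each $\pi_j$ is a permutation, for each $v$ exactly one neck arrives at each marked point. Define $\phi_v$ on $\{\rho\geq Rt\}\subset\Sigma$ to be the corresponding function $\phi^\pm$ for $\rho\leq r_1$ and to be $\phi$ for $\rho\geq2r_1$, interpolating with a cut-off function in between.

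We call the immersion $g_v\iota_{\phi_v}$ the \textit{sheet} $v$. Each neck has a compact middle part, its \textit{core}, which joins two sheets. Sheets and cores together form a closed Legendrian
\begin{equation*}
\iota_t:\Sigma_t\rightarrow\Sph.
\end{equation*}
The group $Z$ acts freely on $\Sigma_t$, and $\iota_t$ is equivariant. We extend $\rho$ to the cores by the constant $Rt$. The \textit{tube} $(v,j)$ is the union of a core and of the two adjacent punctured balls of radius $4\ell$. Distinct tubes are disjoint in $\Sigma_t$.

\begin{prop}\label{prop:approx}
The following hold uniformly for small $t$.
\begin{enumerate}
\item On the sheet $v$, the map $\iota_t-g_v\iota$ and its differential are $O(t^2\sigma)$, and the induced metric is uniformly equivalent to that of $\Sigma$.
\item $\rho$ is a scale function on $\Sigma_t$.
\item The phase of $\iota_t$ satisfies $\theta=O(t^{2+\beta}\sigma)$.
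\end{enumerate}
\end{prop}
\begin{proof}
By Equations \ref{eq:sigma} and \ref{eq:neckexpansion}, the bounds of Equation \ref{eq:phibound} hold also for $\phi_v$. Furthermore, $\phi_v$ and $\nabla\phi_v$ tend to zero uniformly. Equation \ref{eq:dz} now proves (1), and hence (2) on the sheets. The cores, rescaled by $1/t$, converge smoothly to a compact part of the Lawlor neck. This completes (2).

For (3) we consider three regions. For $\rho\leq r_1$ the immersion coincides with a neck, so $\theta=O(t^{1-\beta})$; this suffices by Equation \ref{eq:sigma}. For $\rho\geq2r_1$, Equation \ref{eq:phase} on $\Sigma$ gives $\theta=Q(\phi)=O((t^2\sigma)^2)$, and here $t^2\sigma\leq t^\beta$. In between there is the additional term $(\Delta-2m)(\phi_v-\phi)$. By Equations \ref{eq:phiexpansion} and \ref{eq:neckexpansion} it is
\begin{equation*}
O\big((t/r_1)^{n+2}+r_1+t^{2-\alpha}/r_1\big)=O(t^{1/4+2\beta}),
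\end{equation*}
which again suffices by Equation \ref{eq:sigma}.
\end{proof}

The region $\{\rho\leq2r_1\}$ carries a fraction at most $C(r_1/\ell)^n\rightarrow0$ of the volume. Outside it $t^2\sigma\rightarrow0$, and the points $g_v$ equidistribute in $G$. Lemma \ref{l:average} thus shows that, for smooth $F$ on $\Sph$,
\begin{equation}\label{eq:equidistribution}
\frac1{\vol(\Sigma_t)}\int_{\Sigma_t}F\circ\iota_t\rightarrow\frac1{\vol(\Sph)}\int_\Sph F,\qquad \|\nabla(F\circ\iota_t)\|^2\rightarrow\E(F).
\end{equation}

\section{The Laplace operator on the approximate solutions}\label{s:laplace}

\subsection{Convergence of the spectrum}\label{ss:spectrum}

Along a sequence $t\rightarrow0$, we say that $f_t\in L^2(\Sigma_t)$ \textit{converges} to $F\in L^2(\Sph)$ if $\|f_t-F'\circ\iota_t\|\rightarrow\|F-F'\|$ for every continuous $F'$. By Equation \ref{eq:equidistribution} and the density of continuous functions, this convergence respects linear combinations, inner products and the action of $Z$.

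\begin{prop}\label{prop:rellich}
Assume $\|f_t\|+\|\nabla f_t\|$ is bounded. Then a subsequence converges to some $F\in L^2(\Sph)$, and along it $\E(F)\leq\liminf\|\nabla f_t\|^2$.
\end{prop}
\begin{proof}
\textit{Step 1: the values on adjacent sheets agree.} Restrict $f=f_t$ to the sheet $v$, and extend it over the holes by a fixed extension operator, rescaled. This gives a function $f_v$ on $\Sigma$ whose energy in each hole is bounded by a constant times that in the surrounding annulus. The family $(f_v)$ defines a function $\Phi_t$ on $G\times\Sigma$ with $\|\Phi_t\|+\|\nabla_x\Phi_t\|\leq C$.

Each tube is a chain of at most $C|\log t|$ overlapping pieces: a neighbourhood of the core and dyadic annuli. Each piece satisfies the Poincar\'e inequality at its own scale. Sum along the chain and use Cauchy-Schwarz. We find that the mean of $f$ on a piece of scale $r$ differs from its mean on the outermost piece on the same side by at most
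\begin{equation}\label{eq:chain}
C\Big(r^{2-n}|\log t|\int_{\mathrm{tube}}|\nabla f|^2\Big)^{1/2}.
\end{equation}
A first consequence is that
\begin{equation}\label{eq:nomass}
\int_{\{\rho\leq2r_1\}}f^2\leq Cr_1^2|\log t|\int_{\Sigma_t}|\nabla f|^2+C(r_1/\ell)^n\int_{\Sigma_t}f^2.
\end{equation}
Secondly, let $\bar u(p)$ denote the mean of a function $u$ on the ball $B(p,\ell)\subset\Sigma$. Taking $r=t$ in Equation \ref{eq:chain} and summing over the tubes, we obtain
\begin{equation*}
\frac1{ND}\sum_{v,j}|\bar f_v(p_j)-\bar f_{\pi_jv}(q_j)|^2\leq\frac{Ct^{2-n}|\log t|}{D}\leq Ct^\alpha|\log t|\rightarrow0.
\end{equation*}
This is the reason for our choice of $\ell$.

Let $\Phi_t^L$ be the projection of $\Phi_t$ onto $E_L$ in the variable $x$. The gradient bound gives $\|\Phi_t-\Phi_t^L\|\leq\epsilon_L$, where $\epsilon_L\rightarrow0$ independently of $t$. The balls are disjoint and have volume comparable to $1/D$, so $D^{-1}\sum(|\bar u(p_j)|^2+|\bar u(q_j)|^2)\leq C\|u\|^2$ for all $u$. On $E_L$, means and point values differ by $o(1)$. Lemma \ref{l:concentration} now yields
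\begin{equation}\label{eq:meanfield}
\limsup_{t\rightarrow0}\frac1D\sum_j\delta_j^2\leq C\epsilon_L^2,\qquad \delta_j^2:=\Ex\int_G|\Phi_t^L(g,p_j)-\Phi_t^L(gs_j,q_j)|^2dg.
\end{equation}

\textit{Step 2: the values do not depend on the tangent plane.} For $p\in\Sigma$, let $P_p$ be the orthogonal projection of $L^2(G)$ onto the functions of $g\iota(p)$. Equivalently, $P_p$ averages on the right over the stabilizer of $\iota(p)$. We claim that
\begin{equation}\label{eq:invariance}
\|(\mathrm{Id}-P_{p_j})\Phi_t^L(\cdot,p_j)\|\leq C\delta_j.
\end{equation}
Fix adapted frames $\gamma^+$ at $p_j$ and $\gamma^-$ at $q_j$. Define $U^\pm$ by $U^+(g\gamma^+)=\Phi_t^L(g,p_j)$ and $U^-(g\gamma^-)=\Phi_t^L(g,q_j)$. Then
\begin{equation*}
\delta_j^2=\int_K\int_K\int_G|U^+(gk)-U^-(ga_jk')|^2\,dg\,dk\,dk'.
\end{equation*}
For independent random vectors $X$, $Y$ in a Hilbert space we have
\begin{equation*}
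\Ex|X-Y|^2=\operatorname{Var}X+\operatorname{Var}Y+|\Ex X-\Ex Y|^2.
\end{equation*}
Hence $U^+$ is within $\delta_j$ of its $K$-average. It is also within $2\delta_j$ of the function $g\mapsto\int_KU^-(ga_jk')\,dk'$, which is right-invariant under $a_jKa_j^{-1}=aKa^{-1}$. By Lemma \ref{l:generation}, right translation by any element of $G_0$ moves $U^+$ by at most $C\delta_j$. Averaging over $G_0$ proves the claim.

\textit{Step 3: compactness.} Enumerate the Peter-Weyl components of $L^2(G)$, and let $\Pi_M$ be the projection onto the complement of the first $M$. It commutes with every $P_p$. We claim that $\|P_qP_p\Pi_M\|\rightarrow0$ as $M\rightarrow\infty$, uniformly if $b:=|(\iota(p)|\iota(q))|$ is bounded away from $1$.

To see this, identify the range of $P_p$ with $L^2(\Sph)$. Then $P_pP_qP_p$ becomes a $G$-invariant averaging operator. It averages over points $z'$ such that $(z'|z)$ is distributed as $b^2+(1-b^2)\zeta_1$, with $\zeta$ uniform in the unit sphere of $\C^n$. Since $n\geq2$, this distribution has a density on the unit disc, which depends continuously in $L^1$ on $b\in[0,1)$. The orbits of the stabilizer of $z$ are the level sets of $(\cdot|z)$, so our operator is convolution with an $L^1$ kernel. These operators are therefore compact and norm-continuous in $b$, which proves the claim.

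Set $\bar P:=D^{-1}\sum P_{p_j}$, so that $\|\bar P\Pi_M\|^2\leq D^{-2}\sum_{i,j}\|P_{p_i}P_{p_j}\Pi_M\|$. The projection of $\iota$ to $\C P^n$ is an immersion, so the closed set $\{b=1\}$ has measure zero in $\Sigma\times\Sigma$. By equidistribution of the points $p_j$,
\begin{equation*}
\lim_{M\rightarrow\infty}\limsup_{t\rightarrow0}\|\bar P\Pi_M\|=0.
\end{equation*}
Write $\Pi_M\Phi_t^L=\sum_{i\leq L}U_i(g)Y_i(x)$, using an orthonormal basis of $E_L$. Equidistribution and Equation \ref{eq:invariance} give
\begin{align*}
\|\Pi_M\Phi_t^L\|^2&=\frac1D\sum_j\|\Pi_M\Phi_t^L(\cdot,p_j)\|^2+o(1)\\
&\leq C_L\sum_i\langle\bar PU_i,U_i\rangle+\frac CD\sum_j\delta_j^2+o(1)\\
&\leq C_L\|\bar P\Pi_M\|+C\epsilon_L^2+o(1).
\end{align*}
Choosing first $L$ and then $M$, we see that $\Phi_t$ eventually lies arbitrarily close to a bounded subset of a finite-dimensional space. A subsequence thus converges in $L^2(G\times\Sigma)$ to some $\Phi$.

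\textit{Step 4: identification of the limit.} Let $t\rightarrow0$ in Equations \ref{eq:meanfield} and \ref{eq:invariance}. We can do this because right translation is strongly continuous on $L^2(G)$, the pairs $(p_j,q_j)$ equidistribute and $a_j\rightarrow a$ uniformly. Then let $L\rightarrow\infty$.

Equation \ref{eq:invariance} shows that, for almost every $p$, $\Phi(g,p)=F_p(g\iota(p))$ for some $F_p\in L^2(\Sph)$. Equation \ref{eq:meanfield} shows that $\Phi(g,p)=\Phi(gs,q)$ almost everywhere, where $s=\gamma^+a(\gamma^-)^{-1}$. Since $s\iota(q)=\iota(p)$, the function $F:=F_p$ is independent of $p$.

By Lemma \ref{l:average}, Proposition \ref{prop:approx} (1) and Equation \ref{eq:nomass}, $f_t$ converges to $F$. Finally, the restriction of $\nabla_x\Phi_t$ to $\{\rho\geq2r_1\}$ converges weakly to $\nabla_x\Phi$, and on this set the two metrics agree up to a factor $1+o(1)$. So $\E(F)=\|\nabla_x\Phi\|^2\leq\liminf\|\nabla f_t\|^2$.
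\end{proof}

\begin{corollary}\label{cor:spectrum}
Let $Z'$ be a subgroup of $Z$, possibly trivial. For each $k$, the $k$-th eigenvalue of $\Delta$ on $Z'$-invariant functions on $\Sigma_t$ converges to the $k$-th eigenvalue of $\E$ on $Z'$-invariant functions on $\Sph$. Along subsequences, orthonormal eigenfunctions converge to orthonormal eigenfunctions. In particular, $\Sigma_t$ is connected for small $t$.
\end{corollary}
\begin{proof}
Use polynomials as test functions in the min-max principle. Equation \ref{eq:equidistribution} then bounds the $\limsup$ of each eigenvalue by the claimed limit. Now apply Proposition \ref{prop:rellich} to the first $k$ eigenfunctions. Their limits are orthonormal and invariant, and the energy of the $i$-th limit is at most the $i$-th eigenvalue of $\E$. By induction on $i$, each limit is an eigenfunction and equality holds throughout.
\end{proof}

\subsection{Uniform estimates}\label{ss:estimates}

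The $Z$-invariant polynomials have bidegrees $k\equiv l$ mod $2m$. The corresponding part of the limit spectrum consists of $0$, of $2m$ with eigenspace $\{\mu_A\}$, and of numbers which are at least $4m$. This is true also for $m=3$. We can therefore invert $\Delta-2m$ on invariant functions, up to the moment maps.

Set $T:=(\Delta+1)^{-1}$. By the maximum principle, $T$ preserves positivity and has norm $1$ on $L^\infty$.

\begin{lemma}\label{l:sup}
For small $t$, the equation $(\Delta-2m)f=u+\mu_A\circ\iota_t$ has a solution $(f,A)$ for every $Z$-invariant $u\in L^\infty(\Sigma_t)$. We can choose it linear in $u$, with $f$ invariant and $\|f\|_{L^\infty}+|A|\leq Ct^{-\alpha}\|u\|_{L^\infty}$.
\end{lemma}
\begin{proof}
Assume $\|u\|_{L^\infty}=1$. Let $\mathcal{K}_t$ be the span of the invariant eigenfunctions with eigenvalue in $(m,3m)$. By Corollary \ref{cor:spectrum}, the projection of $\{\mu_A\circ\iota_t\}$ onto $\mathcal{K}_t$ is an isomorphism with bounded inverse. So there is a unique $A$ such that $u':=u+\mu_A\circ\iota_t$ is orthogonal to $\mathcal{K}_t$, and there is a unique invariant solution $f\perp\mathcal{K}_t$. They satisfy $|A|+\|f\|\leq C$.

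We next show that $\|f\|_{L^p}\leq C_p$ for each finite $p\geq2$. Given $\epsilon>0$, choose a convolution operator $S$ on $\Sph$, with a continuous non-negative invariant kernel of integral $1$, such that
\begin{equation*}
\|F-SF\|^2\leq(\epsilon/2)^2(\|F\|^2+\E(F))\quad\text{for all }F.
\end{equation*}
This is possible because the limit spectrum is discrete. Restricting the kernel to $\Sigma_t$ defines an operator $S_t$. It is bounded from $L^2$ to $L^\infty$ uniformly in $t$. By Equation \ref{eq:equidistribution} its norm on $L^\infty$ is eventually at most $2$, and $f_t\rightarrow F$ implies $S_tf_t\rightarrow SF$.

Arguing by contradiction with Proposition \ref{prop:rellich}, we see that $\|f'-S_tf'\|^2\leq\epsilon^2(\|f'\|^2+\|\nabla f'\|^2)$ for all $f'$ and all small $t$. Thus $(\mathrm{Id}-S_t)T$ has norm at most $\epsilon$ on $L^2$ and at most $3$ on $L^\infty$. By the Riesz-Thorin theorem, its norm on $L^p$ is at most $3\epsilon^{2/p}$. Now
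\begin{equation*}
f=(\mathrm{Id}-S_t)T\big((2m+1)f+u'\big)+S_tf.
\end{equation*}
Choosing $\epsilon$ so that $3(2m+1)\epsilon^{2/p}\leq1/2$ proves the $L^p$ bound.

Finally, since $N\leq t^{-C}$, every ball of radius $ct$ has normalized volume at least $t^{C_0}$ for some $C_0$. The interior estimate on such balls gives $\|f\|_{L^\infty}\leq C(t^{-C_0/p}\|f\|_{L^p}+1)$. It remains to take $p\geq C_0/\alpha$.
\end{proof}

Using the notation of Section \ref{ss:graphs}, let $\mathcal{X}$ and $\mathcal{Y}$ be the spaces of $Z$-invariant functions on $\Sigma_t$ of class $C^{2,1/2}$ and $C^{0,1/2}$ respectively, with norms
\begin{equation*}
\|f\|_{\mathcal{X}}:=\sup_x\frac{|f|_x}{\sigma+\rho^{-1}},\qquad \|u\|_{\mathcal{Y}}:=\sup_x\frac{[u]_x}{\sigma}.
\end{equation*}

\begin{prop}\label{prop:inverse}
For small $t$ there exists a linear map $\mathcal{P}:\mathcal{Y}\rightarrow\mathcal{X}$, of norm at most $Ct^{-5\alpha}$, such that $(\Delta-2m)\mathcal{P}u-u$ is always of the form $\mu_A\circ\iota_t$.
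\end{prop}
\begin{proof}
Assume $\|u\|_{\mathcal{Y}}=1$. We begin by constructing a barrier. On the tube $(v,j)$ let $X:=\iota_t-g_v\gamma_j^+d_{\nu_j^+}e_0$ be the position vector with respect to the center of the neck. Then $r:=|X|$ is comparable to $\rho$. Set
\begin{equation*}
W_0:=(t/r)^{\kappa-2}/(\kappa-2).
\end{equation*}
Notice that $\kappa\neq2$ and that $|W_0|\leq Ct^{-\alpha}$. Let $H$ be the mean curvature vector of $\iota_t$ in $\C^m$. By Proposition \ref{prop:approx}, $r|H|\leq C(\ell+t^\beta)$. Hence
\begin{equation*}
\Delta W_0=t^{\kappa-2}r^{-\kappa}\big(n+\langle H,X\rangle-\kappa|X^\top|^2/r^2\big)\geq\tfrac{\alpha}{2}\,t^{\kappa-2}r^{-\kappa}\geq c\sigma.
\end{equation*}
Cut $W_0$ off on the region $\ell\leq r\leq2\ell$. There its Laplacian is bounded by $C\sigma(\ell)\leq Ct^{-2\alpha}$. Summing over the tubes and adding a large multiple of $t^{-2\alpha}$, we obtain a function $W$ such that $(\Delta+1)W\geq c\sigma$ and $|W|\leq Ct^{-2\alpha}$. It follows that $|Tu|\leq Ct^{-2\alpha}$.

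Let $(f',A)$ be the solution given by Lemma \ref{l:sup} for the right hand side $(2m+1)Tu$. Then $f=\mathcal{P}u:=Tu+f'$ solves the required equation, and $|f|+|A|\leq Ct^{-3\alpha}$. Since $\rho^2\sigma\leq Ct^{-\alpha}$, Schauder estimates give
\begin{equation}\label{eq:crude}
|f|_x\leq Ct^{-3\alpha}\rho^{-2},\qquad [\Delta f]_x\leq Ct^{-3\alpha}\sigma.
\end{equation}

We must improve the derivative bounds where $\rho\gg t$. On a given sheet, cut $f$ off on the region $Rt\leq\rho\leq2Rt$ so as to obtain a function $\tilde f$ on $\Sigma$. The metric of the sheet differs from that of $\Sigma$ by $O(t^2\sigma)$, and $\sigma\asymp t^{-2}$ on the cut-off region. Equation \ref{eq:crude} thus gives $|\Delta_\Sigma\tilde f|\leq Ct^{-3\alpha}\sigma$. By Green's representation formula on $\Sigma$,
\begin{equation*}
|\nabla\tilde f|(x)\leq Ct^{-3\alpha}\int_{\{\rho\geq Rt\}}d(x,y)^{1-n}\sigma(y)\,dy\leq Ct^{-3\alpha}\big(\rho(x)\sigma(x)+\sigma(\ell)\big).
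\end{equation*}
Here the first term is the contribution of the nearest ball $B(p,\ell)$ around a marked point, computed using $1<\kappa<n$. The second term bounds the rest, because the integral of $\sigma$ over each such ball is at most $C\sigma(\ell)\ell^n$.

For $\rho\leq2Rt$ the same bound on $\nabla f$ follows directly from Equation \ref{eq:crude}. So $\rho^{-1}|\nabla f|\leq Ct^{-5\alpha}(\sigma+\rho^{-1})$ everywhere. To conclude, apply the Schauder estimates near each point $x$ to $f-f(x)$.
\end{proof}

\section{Special Lagrangian cones of bounded index}\label{s:main}

We are now ready for the main result.

\begin{theorem}\label{thm:main}
Let $m\geq3$ and let $\iota:\Sigma\rightarrow\Sph^{2m-1}$ be any connected SL link. For all sufficiently small $t>0$ there exists a SL cone $\cone_t$ in $\C^m$, with connected immersed link $\Sigma_t$, with the following properties.
\begin{enumerate}
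\item If $m\geq4$ then $\cone_t$ is rigid and $\sind(\cone_t)=m(m+1)$. If $m=3$ then $12\leq\sind(\cone_t)\leq32$.
\item $\Sigma_t$ is a connected sum of $N_t$ copies of $\Sigma$, taken with either orientation, and of $B_t$ copies of $\Sph^1\times\Sph^{m-2}$. As $t\rightarrow0$, the numbers $N_t$ and $B_t/N_t$ and the density of $\cone_t$ tend to infinity.
\item Outside a union of balls whose total volume tends to zero, each copy of $\Sigma$ is $o(1)$-close in $C^1$ to a unitary image of $\iota$.
\item The links equidistribute in $\Sph^{2m-1}$. For each $k$, their $k$-th eigenvalue converges to the $k$-th term of the limit spectrum \ref{eq:limitspectrum}.
\end{enumerate}
\end{theorem}
\begin{proof}
We apply Lemma \ref{l:phase} to $\iota_t$. By Equation \ref{eq:sigma} we have $\sigma+\rho^{-1}\leq Ct^{-2}$ and $(\sigma+\rho^{-1})^2\leq Ct^{-2}\sigma$. Hence $Q$ is defined on the ball of radius $ct^2$ in $\mathcal{X}$. It preserves $Z$-invariance, and
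\begin{equation*}
\|Q(f)-Q(f')\|_{\mathcal{Y}}\leq Ct^{-2}(\|f\|_{\mathcal{X}}+\|f'\|_{\mathcal{X}})\|f-f'\|_{\mathcal{X}}.
\end{equation*}
Proposition \ref{prop:approx} gives $\|\theta\|_{\mathcal{Y}}\leq Ct^{2+\beta}$. Consider the map
\begin{equation*}
f\mapsto\mathcal{P}(\theta+Q(f))
\end{equation*}
on the ball of radius $C_1t^{2+\beta-5\alpha}$, with $C_1$ large. By Proposition \ref{prop:inverse} its Lipschitz constant is at most $Ct^{\beta-10\alpha}$, which tends to zero. So it is a contraction of this ball, and has a fixed point $f$.

Let $\hat\iota_t:=(\iota_t)_f$. By Equation \ref{eq:phase}, the phase of $\hat\iota_t$ is $-\mu_A\circ\iota_t$ for some $A$. Since $\sup|f|_x\leq Ct^{\beta-5\alpha}\rightarrow0$, this is an elliptic equation for $f$, so $f$ is smooth. For the same reason $A\rightarrow0$, $|\hat\iota_t-\iota_t|\rightarrow0$, and the two induced metrics agree up to a factor $1+o(1)$. Lemma \ref{l:conservation} and Equation \ref{eq:equidistribution} now give
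\begin{equation*}
0=\frac1{\vol(\Sigma_t)}\int_{\Sigma_t}(\mu_A\circ\hat\iota_t)\sin(\mu_A\circ\iota_t)=(1+o(1))\|\mu_A\|^2_{L^2(\Sph)}.
\end{equation*}
Thus $A=0$, and $\hat\iota_t$ is a SL link. Let $\cone_t$ be its cone.

Statement (4) follows from Equation \ref{eq:equidistribution}, Corollary \ref{cor:spectrum} and the comparison of the metrics. Statement (3) follows from Proposition \ref{prop:approx}. The connected orientable manifold $\Sigma_t$ is obtained from $N$ copies of $\Sigma$ by attaching $ND$ tubes, and its volume is $(1+o(1))N\vol(\Sigma)$. This proves (2), with $N_t=N$ and $B_t=N(D-1)+1$.

It remains to prove (1). By equidistribution, restriction to $\Sigma_t$ is injective on the constants, the linear functions and the moment maps. These give eigenvalues exactly equal to $0$, $m-1$ and $2m$, with multiplicities at least $1$, $2m$ and $m^2-1$. Now compare (4) with Equation \ref{eq:table}. For $m\geq4$ the only other eigenvalues in $[0,2m]$ are $m(m+1)$ eigenvalues close to $2m-2$. For $m=3$ there are $12$ of these. There are also $20$ further eigenvalues close to $6$, which may lie on either side of it.
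\end{proof}

\begin{example}
Let $\Sigma$ be a great sphere. For $m\geq4$ we obtain rigid cones of index $m(m+1)$ whose links are connected sums of arbitrarily many copies of $\Sph^1\times\Sph^{m-2}$. For $m=3$ we obtain cones of index at most $32$ whose links have arbitrarily large genus and area. In all cases the first non-zero eigenvalue is $m-1$, so these links are minimally immersed by their first eigenfunctions.
\end{example}

Give $\C P^n$ the metric for which the Hopf map is a Riemannian submersion. By Oh's criterion \cite{oh}, a closed minimal Lagrangian in $\C P^n$ is \textit{Hamiltonian stable} if and only if its first non-zero eigenvalue is at least $2(n+1)$.

\begin{corollary}\label{cor:hamiltonian}
For every $n\geq3$ there exists a sequence of Hamiltonian stable minimal Lagrangian immersions of closed connected orientable manifolds into $\C P^n$ which equidistribute, and whose volumes and first Betti numbers tend to infinity. Their only Hamiltonian Jacobi fields are those induced by Killing fields, and no non-zero Killing field is tangent to them.
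\end{corollary}
\begin{proof}
Let $Z':=Z\cap\mathrm{SU}(m)$. This group acts freely on $\Sigma_t$ and preserves its orientation. The link $\hat\iota_t$ induces a minimal Lagrangian immersion of $\Sigma_t/Z'$, which consists of $N/m$ sheets and $ND/m$ tubes.

The $Z'$-invariant polynomials have $k\equiv l$ mod $m$. Since $m\geq4$, Corollary \ref{cor:spectrum} and Equation \ref{eq:table} show that the first non-zero eigenvalue of $\Sigma_t/Z'$ is $2m$, with eigenspace $\{\mu_A\}$. Finally, if the Killing field generated by $\mu_A$ is tangent then $\mu_A$ is constant on the link. Being an eigenfunction it then vanishes, so $A=0$.
\end{proof}

\begin{remark}
The same argument shows that, for $m\geq4$, the cones $\cone_t/Z'$ are \textit{stable} in the Calabi-Yau orbifold $\C^m/Z'$: their only homogeneous harmonic functions of degree in $[0,2]$ are the constants and the moment maps. At such an orbifold point even the stable cones have unbounded density and topology.

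In $\C^m$ itself, no link invariant under a scalar of order at least $4$ can be stable. Indeed, on any link the functions $z_iz_j$ satisfy $\sum|z_iz_j|^2=1$ and $\sum|\nabla(z_iz_j)|^2=2m-2$, and this symmetry makes them orthogonal to the constants and to the linear functions. We do not know the smallest index which occurs infinitely often.
\end{remark}

\begin{remark}\label{rem:immersed}
The growth of the density is not an effect of multiple coverings. By analyticity, $\hat\iota_t$ is a finite covering of a generically injective SL link. The eigenvalues of that link lie between those of $\Sigma_t$ and the min-max values of polynomials, so it also satisfies statements (1) and (4) of Theorem \ref{thm:main}. By the monotonicity formula, its volume in a small ball of radius $r$ centered on it is at least $cr^n$. By equidistribution this is, in the limit, a fraction at most $Cr^{2m-1}$ of its total volume. Its volume therefore tends to infinity.

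A dimension count suggests that these links should typically be embedded, but our estimates are not fine enough to prove it. Whether the index bounds the density of \textit{embedded} links is thus not decided here. Theorem \ref{thm:main} shows that any such bound would have to use embeddedness in an essential way.
\end{remark}

\begin{thebibliography}{99}

\bibitem{alonroichman} N. Alon and Y. Roichman, \emph{Random Cayley graphs and expanders}, Random Structures Algorithms \textbf{5} (1994).

\bibitem{amarzayaohnita} A. Amarzaya and Y. Ohnita, \emph{Hamiltonian stability of certain minimal Lagrangian submanifolds in complex projective spaces}, Tohoku Math. J. \textbf{55} (2003).

\bibitem{bedulligori} L. Bedulli and A. Gori, \emph{A Hamiltonian stable minimal Lagrangian submanifold of projective space with nonparallel second fundamental form}, Transform. Groups \textbf{12} (2007).

\bibitem{bowen} L. Bowen, \emph{Free groups in lattices}, Geom. Topol. \textbf{13} (2009).

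\bibitem{dimlergaia} B. Dimler and F. Gaia, \emph{Special Lagrangians with multiple isolated singularities}, arXiv:2607.26302.

\bibitem{giganteleopardi} G. Gigante and P. Leopardi, \emph{Diameter bounded equal measure partitions of Ahlfors regular metric measure spaces}, Discrete Comput. Geom. \textbf{57} (2017).

\bibitem{harveylawson} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982).

\bibitem{haskins} M. Haskins, \emph{The geometric complexity of special Lagrangian $T^2$-cones}, Invent. Math. \textbf{157} (2004).

\bibitem{haskinskapouleas} M. Haskins and N. Kapouleas, \emph{Special Lagrangian cones with higher genus links}, Invent. Math. \textbf{167} (2007).

\bibitem{hpo} S. Heller, F. Pedit and C. Ouyang, \emph{Embedded special Legendrian surfaces in $\Sph^5$}, arXiv:2604.21521.

\bibitem{joyce:II} D. Joyce, \emph{Special Lagrangian submanifolds with isolated conical singularities. II. Moduli spaces}, Ann. Global Anal. Geom. \textbf{25} (2004).

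\bibitem{joyce:V} D. Joyce, \emph{Special Lagrangian submanifolds with isolated conical singularities. V. Survey and applications}, J. Differential Geom. \textbf{63} (2003).

\bibitem{kahnmarkovic} J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. \textbf{175} (2012).

\bibitem{kapouleas} N. Kapouleas, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J. Differential Geom. \textbf{106} (2017).

\bibitem{korevaar} N. Korevaar, \emph{Upper bounds for eigenvalues of conformal metrics}, J. Differential Geom. \textbf{37} (1993).

\bibitem{lawlor} G. Lawlor, \emph{The angle criterion}, Invent. Math. \textbf{95} (1989).

\bibitem{mclean} R. C. McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. \textbf{6} (1998).

\bibitem{oh} Y.-G. Oh, \emph{Second variation and stabilities of minimal Lagrangian submanifolds in K\"ahler manifolds}, Invent. Math. \textbf{101} (1990).

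\bibitem{ohnita} Y. Ohnita, \emph{Stability and rigidity of special Lagrangian cones over certain minimal Legendrian orbits}, Osaka J. Math. \textbf{44} (2007).

\bibitem{pacini:I} T. Pacini, \emph{Special Lagrangian conifolds, I: Moduli spaces (extended version)}, arXiv preprint, November 2012.

\bibitem{pacini:II} T. Pacini, \emph{Special Lagrangian conifolds, II: Gluing constructions in $\C^m$}, arXiv:1109.3339.

\bibitem{rauchtaylor} J. Rauch and M. Taylor, \emph{Potential and scattering theory on wildly perturbed domains}, J. Funct. Anal. \textbf{18} (1975).

\bibitem{tropp} J. A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012).

\end{thebibliography}

\end{document}
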